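\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mN}{\mathbb{N}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dD}{\mathbf{D}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Dunkl operators and a quantum Blaschke--Santal\'o inequality]
{Dunkl operators and a quantum Blaschke--Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sharp uncertainty relation for the Dunkl transform is obtained, in which position and momentum are measured by an arbitrary even, invariant convex function and its Legendre transform. Among all Hamiltonians of this form, the harmonic oscillator minimizes the sum of the first $j$ eigenvalues, for every $j$, every reflection group and every nonnegative multiplicity function. Versions for radially deformed Fourier transforms are also given. The proof rests on Plancherel's theorem and the maximum principle. It also yields the Blaschke--Santal\'o inequality for Dunkl weights, with a quadratic remainder term, and shows that ellipsoids maximize every moment $\int_K\int_{K^\circ}|\langle x,y\rangle|^p$, $p>-1$, among symmetric convex bodies. The symmetric case of Faifman's conjecture on the volume of Funk balls follows.
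\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In classical harmonic analysis on $\mR^m$, the Laplace operator $\Delta$ and the squared norm $r^2$ generate a copy of $\mathfrak{sl}_2$. The harmonic oscillator $\frac12(r^2-\Delta)$ belongs to this algebra and generates a holomorphic semigroup, which has the Fourier transform as a boundary value (see \cite{Howe}). Heisenberg's inequality expresses that the lowest eigenvalue of the oscillator is $m/2$.

This picture survives several deformations. One can replace $\Delta$ by the Dunkl Laplacian $\Delta_k$ of a finite reflection group $\cG$ (see \cite{Du}), which leads to the Dunkl transform $\cF_k$. One can go on to the operators $r^{2-a}\Delta_k$ and $r^a$, as in \cite{BKO}. Finally, De Bie, {\O}rsted, Somberg and Sou\v{c}ek \cite{DOSS} found a three-parameter family of Dirac operators $\dD$ realizing $\mathfrak{osp}(1|2)$, with transforms $\cF_{\dD}$. They asked for an uncertainty relation and for a study of the holomorphic semigroup. Heisenberg inequalities in these three settings are given in \cite{Ro3}, \cite{BKO} and \cite{DOSS2}, and further uncertainty principles in \cite{Jo}. The Heisenberg inequalities all use the radial weight that belongs to $\mathfrak{sl}_2$.

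The weight $r^2/2$ is however only one member of a large class. Consider even functions $\phi$ and $\psi$ such that
\begin{equation}\label{young}
\phi(x)+\psi(y)\ge\langle x,y\rangle,\qquad x,y\in\mR^m,
\end{equation}
for instance a convex function and its Legendre transform. The Blaschke--Santal\'o inequality, in Ball's functional form (see \cite{Ball1,AKM,FM}), states that
\begin{equation}\label{BS}
\int_{\mR^m}e^{-\phi}dx\int_{\mR^m}e^{-\psi}dy\le(2\pi)^m.
\end{equation}
So the oscillator has the largest partition function among the classical Hamiltonians $\phi(x)+\psi(y)$.

Our first aim is to prove the quantum counterpart of this fact in the Dunkl setting. Let $\phi$ and $\psi$ be moreover $\cG$-invariant, and let $\lambda_1\le\lambda_2\le\ldots$ be the eigenvalues of
\[
H=\phi+\cF_k^{-1}\,\psi\,\cF_k .
\]
We show in theorem \ref{ThmEigen} that
\begin{equation}\label{main}
\lambda_1+\ldots+\lambda_j\ \ge\ \lambda_1^{0}+\ldots+\lambda_j^{0}\qquad\mbox{for all } j\geq 1,
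\end{equation}
where the $\lambda_i^0$ are the eigenvalues of $\frac12(r^2-\Delta_k)$. For $k=0$ and $j=1$ this can be deduced from (\ref{BS}) and Beckner's entropic uncertainty relation \cite{Be}, whose proof depends on ordinary translations. To the best of our knowledge, (\ref{main}) is new for general $k$, and for $j>1$ it is new already for the classical Fourier transform. In that case it gives $\operatorname{Tr}e^{-tH}\le(2\sinh(t/2))^{-m}$, whereas (\ref{BS}) and the Golden--Thompson inequality give only $t^{-m}$.

The proof does not use (\ref{BS}). Instead, we insert $\phi$ and $\psi$ in the kernel of the holomorphic semigroup, at the places where $r^2/2$ occurs. On the boundary of the parameter domain the resulting operators are contractions by Plancherel's theorem, and (\ref{young}) is exactly the condition that controls their growth at infinity. At one interior point the operator has rank one, and its norm there is the square root of the normalized product in (\ref{BS}).

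Our second aim is to draw the geometric consequences. We obtain (\ref{BS}) for all Dunkl weights, with a remainder term and with analogues for moment determinants of every order. For a symmetric convex body $K$ with polar $K^\circ$, and with $B$ the unit ball, the case $k=0$ of theorem \ref{ThmMoments} reads
\begin{equation}\label{mom}
\int_K\int_{K^\circ}|\langle x,y\rangle|^p\,dy\,dx\le\int_B\int_B|\langle x,y\rangle|^p\,dy\,dx,\qquad p>-1.
\end{equation}
For $p=0$ this is the Blaschke--Santal\'o inequality. The case $p=2$ was conjectured by Ball, who proved it for unconditional bodies (see \cite{Ball1,Ball2}); a proof for all symmetric bodies was recently given by B\"or\"oczky, Patsalos and Saroglou \cite{BPS}. Faifman \cite{Fa} treated even integers $p$ for unconditional bodies. He conjectured that ellipsoids maximize the volume of balls in Funk geometry, and for symmetric bodies this follows from (\ref{mom}). Earlier stability estimates for the Blaschke--Santal\'o inequality (see \cite{Bo,BBF}) have exponents that deteriorate with the dimension. Our remainder term uses a different distance, of $L^2$ type, and has the optimal exponent.

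The method has some forerunners. Making the exponents of the weights complex is the idea of Riesz, Thorin and Stein (see \cite{St}). Bianchi and Kelly \cite{BK} gave a different Fourier analytic proof of the Blaschke--Santal\'o inequality, and Nazarov \cite{Na} used complex analysis for the reverse inequality. Nakamura and Tsuji \cite{NT} obtained (\ref{BS}) by heat flow, as the limit of an inequality for the Laplace transform whose constant formally continues Beckner's. The parameter curve used below contains both their exponents and Beckner's.

Section \ref{SecPre} collects the facts on the Dunkl kernel that we need. In section \ref{SecFamily} we construct the holomorphic family and prove the basic estimate. The uncertainty relations are derived in section \ref{SecUnc} and the geometric inequalities in section \ref{SecBS}. Section \ref{SecDef} deals with the radially deformed transforms, and section \ref{SecConcl} lists what remains open.

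\begin{remark}
The root system may be empty and $k$ may vanish. In particular, all results of sections \ref{SecFamily}--\ref{SecBS} apply to the classical Fourier transform, with no symmetry assumption other than evenness.
\end{remark}

\section{Preliminaries on Dunkl operators}
\label{SecPre}

Let $R\subset\mR^m$ be a reduced root system with positive subsystem $R_+$ and reflection group $\cG$, and let $k\ge0$ be a multiplicity function. We write $T_i$ for the Dunkl operators, $\Delta_k=\sum T_i^2$ for the Dunkl Laplacian and $\mu=m+2\sum_{\alpha\in R_+}k_\alpha$ for the Dunkl dimension. The measure
\[
d\omega(x)=c_k^{-1}\prod_{\alpha\in R_+}|\langle\alpha,x\rangle|^{2k_\alpha}dx
\]
is homogeneous of degree $\mu$. We choose $c_k$ such that $\int e^{-r^2/2}d\omega=1$. The space $L^2=L^2(\omega)$ is the sum of the spaces $L^2_+$ and $L^2_-$ of even and odd functions.

The Dunkl kernel $E(x,y)$ is entire and symmetric, and satisfies $E(\zeta x,y)=E(x,\zeta y)$ for $\zeta\in\mC$. For $k=0$ it equals $e^{\langle x,y\rangle}$. We use three known facts about it.

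Firstly (see \cite{dJ}), the Dunkl transform
\[
\cF_kf(y)=\int_{\mR^m}E(-ix,y)f(x)\,d\omega(x)
\]
is unitary on $L^2$, and $\cF_kT_j=iy_j\cF_k$.

Secondly (see \cite{Ro1}), there is a basis $q_1=1,q_2,\ldots$ of the space of polynomials, consisting of real homogeneous polynomials of degrees $n_1\le n_2\le\ldots$, such that
\begin{equation}\label{expansion}
E(x,y)=\sum_{n=0}^\infty E_n(x,y),\qquad E_n(x,y)=\sum_{n_i=n}q_i(x)q_i(y).
\end{equation}
The Hermite polynomials $h_i=e^{-\Delta_k/2}q_i$ form an orthonormal basis of $L^2(e^{-r^2/2}\omega)$. Moreover, one has
\begin{equation}\label{gauss}
\begin{aligned}
e^{-\langle u,u\rangle/2}E(x,u)&=\sum_ih_i(x)q_i(u),\\
\int E(x,u)E(x,v)e^{-r^2/2}d\omega(x)&=e^{(\langle u,u\rangle+\langle v,v\rangle)/2}E(u,v).
\end{aligned}
\end{equation}
The eigenvalues of $\frac12(r^2-\Delta_k)$ are the numbers $\lambda_i^0=\mu/2+n_i$. We put $N_j=n_1+\ldots+n_j$. Similarly, $N_j^+$ and $N_j^-$ denote the sums of the first $j$ even and the first $j$ odd terms of the sequence $(n_i)$.

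Thirdly, by R\"osler's theorem \cite{Ro2}, for each $y\in\mR^m$ there is a probability measure $\eta_y$ on the convex hull of $\cG y$ with
\begin{equation}\label{rosler}
E(x,y)=\int e^{\langle x,\xi\rangle}d\eta_y(\xi),\qquad x\in\mC^m.
\end{equation}

We call two measurable functions $\phi,\psi:\mR^m\to(-\infty,\infty]$ an \emph{admissible pair} if they are even and $\cG$-invariant, each is finite on a set of positive measure, and (\ref{young}) holds. We agree that $e^{-s\phi}=0$ wherever $\phi=\infty$, for every $s$.

\begin{proposition}\label{PropAdm}
An admissible pair has the following properties.
\begin{enumerate}
\item[(i)] There are $\varepsilon,M>0$ with $\phi,\psi\ge\varepsilon r-M$.
\item[(ii)] For $x,y\in\mR^m$ and $\zeta\in\mC$ with $\phi(x)+\psi(y)<\infty$,
\[
|E(\zeta x,y)|\le e^{|\re\zeta|(\phi(x)+\psi(y))},\qquad |E_n(x,y)|\le\frac{(\phi(x)+\psi(y))^n}{n!}.
\]
\item[(iii)] For $\beta>0$, the functions $\phi_\beta(x)=\beta^{-1}\phi(\sqrt\beta x)$ and $\psi_\beta(y)=\beta^{-1}\psi(\sqrt\beta y)$ form an admissible pair.
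\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry, $\phi(x)+\psi(y)\ge|\langle x,gy\rangle|$ for all $g\in\cG$. Together with (\ref{rosler}) this gives (ii). For some $M$, the set $\{\psi\le M\}$ has positive measure and so contains a basis $y_1,\ldots,y_m$. Then $\phi(x)\ge\max_i|\langle x,y_i\rangle|-M$, and the same argument applies to $\psi$. This gives (i), and (iii) is clear.
\end{proof}

In particular, $Z_\phi=\int e^{-\phi}d\omega$ is finite and positive. We write $\nu_\phi$ for the probability measure $Z_\phi^{-1}e^{-\phi}\omega$.

\section{A holomorphic family of contractions}
\label{SecFamily}

Fix an admissible pair. For $\re s\ge0$, choose $\zeta$ and $z$ by
\[
\zeta^2=s^2-\frac14,\qquad z=\frac{\zeta}{s+\frac12},\qquad\mbox{so that}\qquad z^2=\frac{2s-1}{2s+1}.
\]
The map $s\mapsto z^2$ takes the right half-plane conformally onto the unit disc and sends $1/2$ to $0$. We define
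\begin{equation}\label{defA}
A_sf(y)=\Big(s+\frac12\Big)^{\mu/2}\int_{\mR^m}e^{-s(\phi(x)+\psi(y))}E(\zeta x,y)f(x)\,d\omega(x).
\end{equation}
This operator preserves parity, and we denote its restrictions to $L^2_\pm$ by $A_s^\pm$.

\begin{remark}\label{RemGauss}
Take $\phi=\psi=r^2/2$. By (\ref{gauss}), $A_s$ maps $e^{-\langle u,u\rangle/2}E(x,u)e^{-r^2/4}$ to the same expression with $u$ replaced by $zu$. Hence
\[
A_s\big(h_ie^{-r^2/4}\big)=z^{n_i}h_ie^{-r^2/4},
\]
and $A_s$ is the holomorphic Hermite semigroup.
\end{remark}

\begin{lemma}\label{LemA}
One has the following.
\begin{enumerate}
\item[(i)] The kernel of $A_s$ is bounded in modulus by $|s+\frac12|^{\mu/2}e^{-\delta(\phi(x)+\psi(y))}$, where $\delta=\re s-|\re\zeta|$. Here $\delta\ge0$, and $\delta>0$ if $\re s>0$.
\item[(ii)] If $\re s=0$, then $A_s$ is a contraction on $L^2$.
\item[(iii)] On $\re s>0$, the operators $A_s^+$ and $z^{-1}A_s^-$ do not depend on the choice of $\zeta$, and are holomorphic functions of $s$ with values in the Hilbert--Schmidt class.
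\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
2(\re\zeta)^2=\Big|s^2-\frac14\Big|+\re s^2-\frac14\le|s|^2+\re s^2=2(\re s)^2,
\]
with equality only if $s^2\le0$. So (i) follows from proposition \ref{PropAdm}.

If $\re s=0$, then $\zeta=\pm i|s+\frac12|$. By Plancherel's theorem and homogeneity, the kernel $|\zeta|^{\mu/2}E(\zeta x,y)$ defines a unitary operator. The functions $e^{-s\phi}$ and $e^{-s\psi}$ have modulus at most $1$, which proves (ii).

On $L^2_+$ only the terms of (\ref{expansion}) with $n$ even contribute, and on $L^2_-$ only those with $n$ odd. The corresponding kernels, the second one divided by $z$, are holomorphic in $s$. By (i) and proposition \ref{PropAdm} they have, locally uniformly in $s$, a square integrable majorant. This proves (iii).
\end{proof}

Note that for $|\zeta|<\re s$, and so for $s$ near $1/2$, the series obtained by inserting (\ref{expansion}) in (\ref{defA}) converges in the Hilbert--Schmidt norm. We can now prove the basic estimate. We write $\sigma_1(T)\ge\sigma_2(T)\ge\ldots$ for the singular values of a compact operator $T$.

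\begin{theorem}[Basic estimate]\label{ThmBasic}
For every admissible pair, $\re s>0$ and $j\ge1$, one has
\[
\sigma_1(A_s^\pm)\cdots\sigma_j(A_s^\pm)\le|z|^{N_j^\pm}.
\]
In particular, $\|A_s^+\|\le1$ and $\|A_s^-\|\le|z|$. Equality holds throughout for $\phi=\psi=r^2/2$.
\end{theorem}

\begin{proof}
Fix a sign, and let $u_1,\ldots,u_j$ and $v_1,\ldots,v_j$ be orthonormal systems in $L^2_\pm$. We must show that
\begin{equation}\label{detbound}
\big|\det\big[\langle A_su_l,v_{l'}\rangle\big]\big|\le|z|^{N_j^\pm}.
\end{equation}
By lemma \ref{LemA} and dominated convergence, it suffices to do this after restricting the kernel of $A_s$ to the set $\{\phi\le L\}\times\{\psi\le L\}$, for arbitrary $L$. This set is bounded, and $\phi$ and $\psi$ are bounded on it. The restricted operator is still a contraction for $\re s=0$. Let $D$ be the determinant formed with it.

Insert (\ref{expansion}) and apply the Cauchy--Binet formula. With integrals over the restricted sets, we find
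\begin{equation}\label{CB}
D=\Big(s+\frac12\Big)^{j\mu/2}\sum_I\zeta^{\sum_{i\in I}n_i}\,
\det\Big[\int q_ie^{-s\phi}u_l\,d\omega\Big]\det\Big[\int q_ie^{-s\psi}\overline{v_l}\,d\omega\Big].
\end{equation}
Here $I$ runs through the sets of $j$ indices $i$ for which $n_i$ has the given parity, and the matrices are indexed by $i\in I$ and $1\le l\le j$. The sum is understood as a power series in $\zeta$. It is entire in $\zeta$ and $s$, regarded as independent variables.

Every exponent of $\zeta$ in (\ref{CB}) is $N_j^\pm$ plus a nonnegative even integer. Hence
\[
G(s)=z^{-N_j^\pm}D
\]
is single valued and holomorphic on $\re s>-1/2$. On the imaginary axis we have $|z|=1$ and so $|G|\le1$. In the right half-plane the restricted kernel is bounded by $|s+\frac12|^{\mu/2}$ on a set of finite measure, and $|z|\to1$ as $s\to\infty$. Therefore $G$ grows at most polynomially. The Phragm\'en--Lindel\"of principle gives $|G|\le1$ for $\re s\ge0$, which is (\ref{detbound}). The last assertion follows from remark \ref{RemGauss}.
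\end{proof}

At $s=1/2$ we have $\zeta=0$, and $A_{1/2}$ has the kernel $e^{-\psi(y)/2}e^{-\phi(x)/2}$. It follows that
\begin{equation}\label{centre}
Z_\phi Z_\psi=\|A_{1/2}\|^2\le1.
\end{equation}
For $k=0$ this is (\ref{BS}).

\section{Uncertainty relations}
\label{SecUnc}

For $0<s<1/2$ the number $\zeta$ is imaginary, so theorem \ref{ThmBasic} becomes a statement about the Dunkl transform.

\begin{theorem}[Singular values]\label{ThmSing}
Let $(\phi,\psi)$ be admissible, $\tau>0$, $t=\sinh\tau$ and $B_t=e^{-t\psi}\cF_ke^{-t\phi}$. Then
\[
\sigma_1(B_t)\cdots\sigma_j(B_t)\le e^{-\tau(j\mu/2+N_j)},\qquad j\ge1.
\]
The same holds on $L^2_\pm$ with $N_j^\pm$ in place of $N_j$. Equality holds for $\phi=\psi=r^2/2$.
\end{theorem}

\begin{proof}
Put $s=\frac12\tanh\tau$ and $\beta=1/(2\cosh\tau)$. We can take $\zeta=-i\beta$, and then
\[
\frac s\beta=t,\qquad\frac{s+\frac12}{\beta}=e^\tau,\qquad|z|=e^{-\tau}.
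\]
Let $S$ be the unitary dilation $Sf(x)=\beta^{\mu/4}f(\sqrt\beta x)$. The operator with kernel $E(-i\beta x,y)$ is $\beta^{-\mu/2}S\cF_kS^{-1}$. Hence the operator $A_s$ of the pair $(\phi_\beta,\psi_\beta)$ is given by
\begin{equation}\label{AB}
A_s=e^{\tau\mu/2}\,SB_tS^{-1}.
\end{equation}
Theorem \ref{ThmBasic} now gives the result on $L^2_\pm$. The $j$ largest singular values on $L^2$ consist of the $j_+$ largest on $L^2_+$ and the $j_-$ largest on $L^2_-$, for some $j_++j_-=j$. As $N^+_{j_+}+N^-_{j_-}\ge N_j$, the theorem follows.
\end{proof}

Next we consider the closed, semibounded quadratic form
\[
\cQ(f)=\int\phi\,|f|^2d\omega+\int\psi\,|\cF_kf|^2d\omega .
\]
It defines the operator $H$ of the introduction, on the closure of the form domain. Let $\lambda_1\le\lambda_2\le\ldots$ be its min-max values, with $\lambda_j=\infty$ if the form domain has dimension less than $j$.

\begin{theorem}[Quantum Blaschke--Santal\'o inequality]\label{ThmEigen}
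Let $(\phi,\psi)$ be admissible. Every orthonormal system $f_1,\ldots,f_j$ in $L^2$ satisfies
\[
\cQ(f_1)+\ldots+\cQ(f_j)\ge\frac{j\mu}2+N_j .
\]
For systems in $L^2_\pm$ one can replace $N_j$ by $N_j^\pm$. Consequently $H$ has discrete spectrum and (\ref{main}) holds, with equality for all $j$ if $\phi=\psi=r^2/2$.
\end{theorem}

\begin{proof}
We may assume that all $\cQ(f_i)$ are finite. Put $a_i=(1-e^{-t\phi})f_i$ and $b_i=(1-e^{-t\psi})\cF_kf_i$. For $0<t\le1$ we have $t^{-1}(1-e^{-t\phi})^2\le C(1+|\phi|)$, and the left-hand side tends to $0$ with $t$ wherever $\phi$ is finite. By dominated convergence $\|a_i\|^2=o(t)$, and likewise $\|b_i\|^2=o(t)$. Therefore
\begin{align*}
\langle B_tf_i,\cF_kf_l\rangle&=\delta_{il}-\langle a_i,f_l\rangle-\langle\cF_kf_i,b_l\rangle+\langle\cF_ka_i,b_l\rangle\\
&=\delta_{il}-t\,\cQ(f_i,f_l)+o(t).
\end{align*}
The determinant of this matrix is $1-t\sum\cQ(f_i)+o(t)$. By theorem \ref{ThmSing}, its modulus is at most $1-t(j\mu/2+N_j)+o(t)$. This proves the inequality, and the same argument applies on $L^2_\pm$. It follows that $\lambda_j\ge\mu/2+N_j/j\to\infty$, so the spectrum is discrete.
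\end{proof}

For a symmetric convex body $K$ we write $\|\cdot\|_K$ for the norm with unit ball $K$.

\begin{corollary}
For every admissible pair and $t>0$,
\[
\operatorname{Tr}e^{-tH}\le\frac{e^{-t\mu/2}}{(1-e^{-t})^m}.
\]
If $K$ is a symmetric $\cG$-invariant convex body, $1<p<\infty$, $1/p+1/p'=1$ and $\|f\|=1$, then
\[
\Big(\int\|x\|_K^p\,|f|^2d\omega\Big)^{1/p}\Big(\int\|y\|_{K^\circ}^{p'}\,|\cF_kf|^2d\omega\Big)^{1/p'}\ge\frac\mu2 .
\]
\end{corollary}

\begin{proof}
By (\ref{main}), the sequence $(-t\lambda_i)$ is weakly majorized by $(-t\lambda_i^0)$, and the exponential is convex and increasing. This gives the first claim. For the second, take $j=1$, $\phi=\|ux\|_K^p/p$ and $\psi=\|y/u\|_{K^\circ}^{p'}/p'$, and minimize over $u>0$.
\end{proof}

The Schwarz--Pick lemma improves the bound on the lowest eigenvalue.

\begin{proposition}\label{PropRefined}
Put $\kappa=\big(2^\mu\int e^{-2\phi}d\omega\int e^{-2\psi}d\omega\big)^{1/2}$. Then $\kappa\le1$, and every even $f$ with $\|f\|=1$ satisfies
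\[
\cQ(f)\ge\frac\mu2+2\,\frac{1-\kappa}{1+\kappa}.
\]
\end{proposition}

\begin{proof}
We use the notation of the proof of theorem \ref{ThmSing}. Put $\kappa_\beta^2=Z_{\phi_\beta}Z_{\psi_\beta}$, which is at most $1$ by (\ref{centre}). Then $\kappa_\beta\to\kappa_{1/2}=\kappa$ as $\tau\to0$. For the pair $(\phi_\beta,\psi_\beta)$ and even unit vectors $u,v$, the function $\langle A_su,v\rangle$ is holomorphic in $z^2$ on the unit disc. It is bounded by $1$, and by $\kappa_\beta$ at the origin. So (\ref{AB}) and the Schwarz--Pick lemma give
\[
e^{\tau\mu/2}|\langle B_tf,\cF_kf\rangle|\le\frac{\kappa_\beta+e^{-2\tau}}{1+\kappa_\beta e^{-2\tau}}=1-2\tau\,\frac{1-\kappa}{1+\kappa}+o(\tau).
\]
It remains to insert $\langle B_tf,\cF_kf\rangle=1-t\cQ(f)+o(t)$.
\end{proof}

\section{Inequalities of Blaschke--Santal\'o type}
\label{SecBS}

\subsection{Functions}

We now look at $A_s$ near $s=1/2$. Introduce the quadratic form and the constant
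\[
Q_\phi(y)=\int E_2(x,y)\,d\nu_\phi(x),\qquad C_\phi=\frac\mu2-\int\phi\,d\nu_\phi .
\]
By (\ref{rosler}) we have $2E_2\ge E_1^2$. As the bilinear form $E_1$ is nondegenerate, $Q_\phi$ is positive definite.

\begin{theorem}[Remainder term]\label{ThmStab}
Every admissible pair satisfies
\[
Z_\phi Z_\psi\Big(1+\int\big(\psi-Q_\phi-C_\phi\big)^2d\nu_\psi\Big)\le1 .
\]
\end{theorem}

\begin{proof}
Let $u=Z_\phi^{-1/2}e^{-\phi/2}$ and $\xi=z^2$. By theorem \ref{ThmBasic}, $A_su=\sum_ng_n\xi^n$ is a holomorphic map from the unit disc to the closed unit ball of $L^2$. Parseval's identity on the circles $|\xi|=\mbox{const}$ gives $\|g_0\|^2+\|g_1\|^2\le1$. Now $s+\frac12=(1-\xi)^{-1}$ and $\zeta^2=\xi(1-\xi)^{-2}$. Expanding (\ref{defA}) to first order in $\xi$, we obtain
\[
g_0=Z_\phi^{1/2}e^{-\psi/2},\qquad g_1=(C_\phi+Q_\phi-\psi)\,g_0 .\qedhere
\]
\end{proof}

This also settles the cases of equality.

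\begin{proposition}\label{PropEq}
Let $(\phi,\psi)$ be admissible, with $\phi$ convex and lower semicontinuous and $\psi$ its Legendre transform. The following are equivalent:
\begin{enumerate}
\item[(i)] $Z_\phi Z_\psi=1$;
\item[(ii)] $\lambda_1=\mu/2$;
\item[(iii)] $\phi(x)=\frac12\langle Mx,x\rangle+\mbox{const}$, with $M$ positive definite and commuting with $\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (i). Theorem \ref{ThmStab}, with $\phi$ and $\psi$ interchanged, shows that $\phi=Q_\psi+C_\psi$ almost everywhere on $\{\phi<\infty\}$. By convexity, $\phi\ge Q_\psi+C_\psi$ everywhere. So $\psi$ is finite everywhere, and theorem \ref{ThmStab} gives $\psi=Q_\phi+C_\phi$. Hence (iii) holds.

Assume (ii). As $\cQ\ge\mu/2+1$ on odd unit vectors, there is an even ground state. Proposition \ref{PropRefined} gives $\kappa=1$. This is (i) for the pair $(\phi_{1/2},\psi_{1/2})$, so (iii) holds.

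Assume (iii), where we may take the constant to be $0$. Every root is an eigenvector of $M$, so the substitution $x\mapsto M^{1/2}x$ multiplies $\omega$ by a constant. This gives (i). The function $f=e^{-\phi}$ is invariant, so that $T_if=\partial_{x_i}f$. Therefore $\int\psi|\cF_kf|^2d\omega=\int\phi f^2d\omega=\frac\mu4\|f\|^2$, which gives (ii).
\end{proof}

For $d\in\mN$, consider the moment determinant
\[
D_d(\phi)=\det\Big[\int q_iq_l\,e^{-\phi}d\omega\Big],
\]
where $i$ and $l$ run through the indices for which the degree is at most $d$ and has the parity of $d$. Since $h_i-q_i$ has lower degree than $q_i$ and the same parity, $D_d(r^2/2)=1$.

\begin{theorem}[Higher moments]\label{ThmDet}
Every admissible pair satisfies
\begin{enumerate}
\item[(i)] $D_d(\phi)D_d(\psi)\le1$ for all $d\in\mN$;
\item[(ii)] $\iint E_1(x,y)^2e^{-\phi(x)-\psi(y)}d\omega(x)d\omega(y)\le m$;
\item[(iii)] $\iint E(zx,y)\,e^{-\phi(x)-\psi(y)}d\omega(x)d\omega(y)\le(1-z^2)^{-\mu/2}$ for $0\le z<1$.
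\end{enumerate}
All three are equalities for $\phi=\psi=r^2/2$.
\end{theorem}

\begin{proof}
(i) Let $I$ be the set of indices occurring in $D_d$, and $j$ its cardinality. Choose for $(u_l)$ an orthonormal basis of the span of $q_ie^{-\phi/2}$, $i\in I$, and choose $(v_l)$ likewise with $\psi$. Near $s=1/2$, formula (\ref{CB}) holds without restricting the kernel, and $I$ is the only set that gives the lowest power of $\zeta$. At $s=1/2$ its coefficient has modulus $(D_d(\phi)D_d(\psi))^{1/2}$. Divide (\ref{detbound}) by its right-hand side and let $s\to1/2$.

(ii) At $s=1/2$, the contraction $z^{-1}A_s^-$ has the kernel $e^{-\psi(y)/2}E_1(x,y)e^{-\phi(x)/2}$. Its rank is at most $m$, so the square of its Hilbert--Schmidt norm is at most $m$.

(iii) Take $\beta=s+\frac12=(1-z^2)^{-1}$, so that $\zeta=\beta z$. For the pair $(\phi_\beta,\psi_\beta)$, theorem \ref{ThmBasic} and (\ref{centre}) give $\langle A_se^{-\phi_\beta/2},e^{-\psi_\beta/2}\rangle\le1$. After a change of variables, the left-hand side is $\beta^{-\mu/2}$ times the integral in (iii).

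The statement on equality follows from remark \ref{RemGauss}.
\end{proof}

\subsection{Convex bodies}

Let $m\ge2$, and let $K$ be a symmetric $\cG$-invariant convex body. The functions $\phi=\frac12\|\cdot\|_K^2$ and $\psi=\frac12\|\cdot\|_{K^\circ}^2$ form an admissible pair. Polar coordinates give $Z_\phi=\omega(K)/\omega(B)$ and $C_\phi=0$. Hence
\begin{equation}\label{bodies}
\omega(K)\,\omega(K^\circ)\le\omega(B)^2,
\end{equation}
with equality exactly for the $\cG$-invariant ellipsoids. We state the remainder term in the classical case, writing $|K|$ for the volume.

\begin{corollary}\label{CorStab}
Let $K\subset\mR^m$ be any symmetric convex body, and put
\[
\ell_K(y)=\frac{m+2}{|K|}\int_K\langle x,y\rangle^2dx .
\]
Then
\[
\frac{|B|^2}{|K||K^\circ|}\ge1+\frac{m(m+2)}{4|K^\circ|}\int_{K^\circ}\Big(1-\frac{\ell_K(y)}{\|y\|_{K^\circ}^2}\Big)^2dy .
\]
\end{corollary}

\begin{proof}
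Apply theorem \ref{ThmStab} with $k=0$, for which $Q_\phi=\ell_K/2$. Under $\nu_\psi$, the variable $\|y\|_{K^\circ}$ has fourth moment $m(m+2)$. It is independent of $y/\|y\|_{K^\circ}$, and the latter has the same law as under the uniform distribution on $K^\circ$.
\end{proof}

\begin{remark}
Let $K$ have support function $1+\varepsilon Y$, with $Y$ a spherical harmonic of degree $4$ and mean square $1$. Up to $O(\varepsilon^3)$, the two sides in corollary \ref{CorStab} are $1+m(m+4)\varepsilon^2$ and $1+m(m+2)\varepsilon^2$. So the exponent $2$ is optimal, and the constant is optimal up to a factor $(m+4)/(m+2)$.
\end{remark}

For bodies, the argument of section \ref{SecFamily} can also be carried out on the sphere, with the degree of homogeneity as the complex parameter. For $p>-1$ we put
\[
\Theta_p(x,y)=\int|\langle x,\xi\rangle|^pd\eta_y(\xi),\qquad I_p(K)=\int_K\int_{K^\circ}\Theta_p(x,y)\,d\omega(y)\,d\omega(x).
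\]
The kernel $\Theta_p$ is homogeneous of degree $p$ in each variable. For $k=0$ it equals $|\langle x,y\rangle|^p$.

\begin{theorem}[All moments]\label{ThmMoments}
For every symmetric $\cG$-invariant convex body $K$ and every $p>-1$,
\[
\frac{I_p(K)}{I_p(B)}\le\frac{\big(\omega(K)\,\omega(K^\circ)\big)^{1/2}}{\omega(B)}\le1 .
\]
One has $I_p(K)=I_p(B)$ if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
Give $\mS^{m-1}$ the probability measure $d_k\theta$ induced by $\omega$. Let $\Pi_n$ be the orthogonal projection onto the space $\cH_n$ of Dunkl harmonics of degree $n$. Let $\pi$ be the probability measure on $[-1,1]$ proportional to $(1-t^2)^{(\mu-3)/2}dt$, and $P_n$ its orthogonal polynomials with $P_n(1)=1$.

By the Funk--Hecke formula of \cite{Xu}, for continuous $f$ the kernel $\int f(\langle\theta,\xi\rangle)d\eta_{\theta'}(\xi)$ acts on $\cH_n$ as the scalar $\int fP_n\,d\pi$. As $|P_n|\le1$, this extends to $f=|t|^p$ by monotone convergence. Now
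\[
P_{2j}(t)={}_2F_1\Big(-j,\,j+\frac\mu2-1;\,\frac{\mu-1}2;\,1-t^2\Big).
\]
Termwise integration and the Chu--Vandermonde identity yield
\[
\frac{\int|t|^pP_{2j}\,d\pi}{\int|t|^p\,d\pi}={}_2F_1\Big(-j,\,j+\frac\mu2-1;\,\frac{\mu+p}2;\,1\Big)=\prod_{l=0}^{j-1}\frac{p-2l}{p+\mu+2l}=:b_j(p).
\]
Each $b_j$ is a Blaschke product in the half-plane $\re p>-\mu/2$, so $|b_j|\le1$ there.

Let $\rho_K=1/\|\cdot\|_K$ be the radial function of $K$, and define
\[
J(p)=\sum_{j=0}^\infty b_j(p)\int_{\mS^{m-1}}\big(\Pi_{2j}\rho_K^{\mu+p}\big)\,\rho_{K^\circ}^{\mu+p}\,d_k\theta .
\]
The maps $p\mapsto\rho_K^{\mu+p}$ and $p\mapsto\rho_{K^\circ}^{\mu+p}$ are entire with values in $L^2(d_k\theta)$. So the series converges locally uniformly on $\re p\ge-\mu/2$, and
\[
|J(p)|\le\|\rho_K^{\mu+p}\|_2\,\|\rho_{K^\circ}^{\mu+p}\|_2 .
\]
Thus $J$ is continuous on the closed half-plane, holomorphic inside, and of exponential type. On the line $\re p=-\mu/2$, the right-hand side equals $(\omega(K)\omega(K^\circ))^{1/2}/\omega(B)$.

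For real $p>-1$, polar coordinates show that $J(p)=I_p(K)/I_p(B)$. If $p\ge0$, then $\Theta_p\le1$ on $K\times K^\circ$, so $I_p(K)$ is bounded. On the other hand, $I_p(B)$ is a constant times $(\mu+p)^{-2}\int|t|^pd\pi$, which decays like a power of $p$. Hence $J$ grows at most polynomially on the positive real axis.

A function of exponential type in a half-plane that has this property attains its supremum over the boundary line (see \cite[Chapters 1 and 6]{Boas}). This gives the first inequality, and the second is (\ref{bodies}).

If $I_p(K)=I_p(B)$, then equality holds in (\ref{bodies}), so $K$ is an ellipsoid. Conversely, for an ellipsoid $J(0)=1$, and $J\equiv1$ by the maximum principle.
\end{proof}

In the Funk geometry of $K$, the forward balls centred at the origin are the sets $tK$ with $0<t<1$. Up to a constant, their Holmes--Thompson volume is
\[
V_t(K)=\int_{tK}|(K-x)^\circ|\,dx=t^m\int_K\int_{K^\circ}\frac{dy\,dx}{(1-t\langle x,y\rangle)^{m+1}}.
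\]
The next result is the symmetric case of the conjecture in \cite{Fa}.

\begin{corollary}
For every symmetric convex body $K$ and $0<t<1$ one has $V_t(K)\le V_t(B)$, with equality exactly for ellipsoids.
\end{corollary}

\begin{proof}
Expand the integrand in powers of $t$. The odd terms vanish, and the others are positive multiples of $I_{2j}(K)$ with $k=0$.
\end{proof}

\section{Radially deformed Fourier transforms}
\label{SecDef}

In this section $a>0$ and $\varrho=\varrho(x)=(2/a)^{1/2}r^{a/2}$.

\subsection{The transform $\cF_{\dD}$}

With $\underline{x}=\sum e_ix_i$ the Clifford vector variable and $\mathbb{E}$ the Euler operator, the Dirac operator of \cite{DOSS} is
\[
\dD=r^{1-\frac a2}\sum_ie_iT_i+b\,r^{-\frac a2-1}\underline{x}+c\,r^{-\frac a2-1}\underline{x}\,\mathbb{E}.
\]
We take $b\in\mR$ and $c>-1$. Put
\[
\beta_\ell=-\frac{b+c\ell}{1+c},\qquad\frac{\gamma_\ell}a=\frac12+\frac{\mu-1+2\ell}{a(1+c)} .
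\]
We recall the following from \cite[Sections 4 and 5]{DOSS}. Let $M_\ell$ run through an orthonormal basis of the Dunkl monogenics of degree $\ell$, for all $\ell$. The Hilbert space of $\cF_{\dD}$ is the orthogonal sum of the spaces of functions
\[
g(\varrho)\,r^{\beta_\ell}M_\ell\qquad\mbox{and}\qquad g(\varrho)\,r^{\frac a2-1}\underline{x}\,r^{\beta_\ell}M_\ell .
\]
Put $\nu=\gamma_\ell/a-1$ in the first case and $\nu=\gamma_\ell/a$ in the second. On each summand, the norm is a multiple of the norm of $g$ in $L^2(\varrho^{2\nu+1}d\varrho)$. The transform $\cF_{\dD}$ multiplies $g=L_j^\nu(\varrho^2)e^{-\varrho^2/2}$ by $(-1)^j$ times a phase independent of $j$.

\begin{theorem}\label{ThmDirac}
Let $\phi,\psi:[0,\infty)\to(-\infty,\infty]$ be measurable, each finite on a set of positive measure, with $\phi(u)+\psi(v)\ge uv$. For every $j$, the sum of the first $j$ eigenvalues of
\[
\phi(\varrho)+\cF_{\dD}^{-1}\,\psi(\varrho)\,\cF_{\dD}
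\]
is at least its value for $\phi(u)=\psi(u)=u^2/2$. In particular, the lowest eigenvalue is at least $\frac12+\frac{\mu-1}{a(1+c)}$.
\end{theorem}

\begin{proof}
The operator preserves each summand, and $\nu\ge-1/2$ on each. Up to a phase, $\cF_{\dD}$ acts there as the even part of the rank one Dunkl transform with $k=\nu+\frac12$, since both have the same eigenfunctions and eigenvalues. By theorem \ref{ThmEigen}, the partial sums of the eigenvalues on this summand dominate those of $\nu+1,\nu+3,\ldots$, with equality in the quadratic case. The first $j$ eigenvalues of the direct sum consist of initial segments of the spectra of finitely many summands. The theorem follows by adding the corresponding inequalities.
\end{proof}

If $c=2/a-1$, then $\cF_{\dD}$ is conjugate to $\cF_k$ by the generalized Kelvin transformation of \cite{DOSS}. In that case the results of section \ref{SecUnc} carry over with nonradial weights.

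\subsection{The case $a=2/n$}

Let $\cF_{k,a}$ be the transform of \cite{BKO}. It is unitary on $L^2(\omega_a)$, where $\omega_a$ is the multiple of $r^{a-2}\omega$ with $\int e^{-r^a/a}d\omega_a=1$. We assume that $m\ge2$, $\mu>2$ and $a=2/n$ with $n\ge2$ an integer.

\begin{theorem}
Let $\phi,\psi:\mR^m\to(-\infty,\infty]$ be measurable, $\cG$-invariant, and each finite on a set of positive measure. If $n$ is odd, assume that they are even. Suppose that
\[
\phi(x)+\psi(y)\ge\frac2a\,(|x||y|)^{a/2}\cos\Big(\frac a2\angle(x,y)\Big).
\]
Then the partial sums of the eigenvalues of $\phi+\cF_{k,a}^{-1}\psi\cF_{k,a}$ dominate those of $\frac1a(r^a-r^{2-a}\Delta_k)$, and
\[
\int e^{-\phi}d\omega_a\int e^{-\psi}d\omega_a\le1 .
\]
Equality holds in both statements for $\phi=\psi=r^a/a$.
\end{theorem}

\begin{proof}
Put $\nu=n(\mu-2)/2$. The measure $\omega_a$ is homogeneous of degree $2\nu+2$ in $\varrho$. Write $x'=x/|x|$, and let $Y_\ell$ be the reproducing kernel of $\cH_\ell$ for the measure $d_k\theta$. Define
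\[
\mathcal{K}(\zeta;x,y)=\sum_{\ell,j\ge0}\frac{\Gamma(\nu+1)}{j!\,\Gamma(\nu+n\ell+j+1)}\Big(\frac{\zeta\varrho(x)\varrho(y)}2\Big)^{n\ell+2j}Y_\ell(x',y').
\]
By \cite{BKO}, $\mathcal{K}(-i;\cdot,\cdot)$ is the kernel of $\cF_{k,a}$. The eigenvalues of $\frac1a(r^a-r^{2-a}\Delta_k)$ are $\nu+1+n\ell+2j$, each pair $(\ell,j)$ having multiplicity $\dim\cH_\ell$. So this series is an expansion of the form (\ref{expansion}), with the numbers $n\ell+2j$ as the $n_i$. For odd $n$, the parity of $n\ell+2j$ is that of $\cH_\ell$. For even $n$ all exponents are even, and no splitting by parity is needed.

By \cite[Section 4]{GIT}, which builds on \cite{CDL}, $\mathcal{K}(\zeta;x,y)$ is an average of exponentials $e^{\zeta\varrho(x)\varrho(y)t}$ with respect to a probability measure independent of $\zeta$. Each $t$ that occurs is a convex combination of the numbers $\cos\frac{\theta-2\pi l}n$, $l=0,\ldots,n-1$. Here $\theta\in[0,\pi]$ is such that $\cos\theta=\langle x',\xi\rangle$ for some $\xi$ in the convex hull of $\cG y'$. Thus $|t|\le\cos\frac\theta n$ for even $n$, and $|t|\le\cos\frac{\min(\theta,\pi-\theta)}n$ for odd $n$. The hypothesis and the symmetries of $\phi$ and $\psi$ then give
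\[
\varrho(x)\varrho(y)|t|\le\phi(x)+\psi(y).
\]

This is the analogue of proposition \ref{PropAdm}(ii). Part (i) holds with $\varrho$ in place of $r$, because a set of positive measure contains points in two different directions. Part (iii) holds for the dilations $\varrho\mapsto\sqrt\beta\varrho$. Apart from unitarity and homogeneity, nothing else was used to prove theorems \ref{ThmBasic}--\ref{ThmEigen} and (\ref{centre}). These proofs therefore apply with $\mathcal{K}(\zeta;x,y)$ in place of $E(\zeta x,y)$ and $2\nu+2$ in place of $\mu$. The statement on equality follows from $\cF_{k,a}^{-1}r^a\cF_{k,a}=-r^{2-a}\Delta_k$ (see \cite{BKO}).
\end{proof}

\section{Conclusions and outlook for further research}
\label{SecConcl}

We have seen that the extremal role of the harmonic oscillator, both in Heisenberg's inequality and in the Blaschke--Santal\'o inequality, comes from one holomorphic family of contractions. Several questions are not answered by this.

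The sharp Hausdorff--Young inequality for $\cF_k$ is not obtained here. With $1/p=s+\frac12$, it would give $\|A_s\|\le(Z_\phi Z_\psi)^s$ for $0<s<1/2$, without assuming (\ref{young}). Our argument needs (\ref{young}) to control the growth at infinity.

Evenness is what makes the family single valued near $s=1/2$. We therefore do not treat nonsymmetric bodies, and it would be interesting to see how a centering condition could replace evenness. For the same reason, theorem \ref{ThmDirac} is restricted to radial weights. Finally, we do not know whether $\lambda_j\ge\lambda_j^0$ holds for each individual $j$.

\end{document}
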